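\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,slashed,mathrsfs}
\newtheorem{bigtheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\sg}{\slashed{g}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\Db}{\underline{D}}
\newcommand{\Xb}{\underline{X}}
\newcommand{\hXb}{\hat{\underline{X}}}
\newcommand{\etab}{\underline{\eta}}
\newcommand{\bb}{\underline{b}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\nab}{\mathring{\nabla}}
\newcommand{\LZ}{\mathcal{L}_Z}
\newcommand{\OL}{O(\Lambda^{-1})}

\title{Naked Singularities for the Einstein Vacuum Equations:\\ Smooth Exteriors with Large Twist}
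\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct exterior regions of naked singularities for the Einstein vacuum equations in $3+1$ dimensions which are $C^\infty$ up to and including the past light cone of the singular point. The solutions are exactly $\kappa$-self-similar near the singularity, and $\kappa$ may be any number in $(0,1/2)$ outside an explicit discrete set. In particular, the mass ratio on the cone can be made arbitrarily close to any value in $[0,1/2]$. The earlier vacuum examples, due to Rodnianski and Shlapentokh-Rothman, are $C^{1,s}$ with $s$ small and require $\kappa\ll1$. The new mechanism is a rapid twist of an almost round cone, whose radiation acts as the null dust of a self-similar Vaidya spacetime. We do not construct an interior region.
\end{abstract}

\section{Introduction}

Penrose's weak cosmic censorship conjecture \cite{Pen} predicts that singularities of asymptotically flat solutions of
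\begin{equation}\label{EVE}
\Ric(g)=0
\end{equation}
cannot generically be seen from far away. We use the formulation of visibility in \cite{Chr99,RSR}.

\begin{definition}\label{def}
Let $\mathcal H$ be an asymptotically flat outgoing null hypersurface with geodesic generator $L'$, and let $\Lb'$ be the conjugate null normal of its affine sections, with $g(L',\Lb')=-2$. Future null infinity is \emph{incomplete} if there are points of $\mathcal H$ tending to infinity at which the maximal future geodesics with initial velocity $\Lb'$ have uniformly bounded affine length.
\end{definition}

The past light cone of a naked singularity separates an interior region from an exterior region, and the exterior decides whether the singularity is visible. Christodoulou \cite{Chr94} constructed both regions for a spherically symmetric scalar field. For \eqref{EVE}, Rodnianski and Shlapentokh-Rothman \cite{RSR} constructed exteriors based on a twisted self-similarity with a parameter $\kappa\sim\epsilon^2\ll1$, and Shlapentokh-Rothman \cite{SR1} supplied interiors.

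The exteriors of \cite{RSR} are $C^N$ away from the cone, but only $C^{1,c\epsilon^2}$ on it. Their initial data are therefore already mildly singular. The authors point out this loss of regularity, and they ask how large $\kappa$ can be. Our theorem addresses both points.

\begin{bigtheorem}\label{main}
Let $0<\kappa<1/2$ and assume that $2/(1-2\kappa)$ is not an integer. For every sufficiently large $\Lambda$ there is a solution of \eqref{EVE} on $\mathcal M=\{(u,v,\theta)\in[-1,0)\times[0,\infty)\times\mathbb S^2\}$ of the form
\begin{equation}\label{form}
g=-2\Omega^2(du\otimes dv+dv\otimes du)+\sg_{AB}(d\theta^A-b^Adu)\otimes(d\theta^B-b^Bdu)
\end{equation}
with the following properties.
\begin{enumerate}
\item The metric is $C^\infty$ on all of $\mathcal M$. Near $\{v=0\}$ it is real analytic, and it continues across $\{v=0\}$ as a vacuum metric.

\item There is $v_0>0$ such that $K=u\partial_u+(1-2\kappa)v\partial_v$ satisfies $\mathcal L_Kg=2g$ throughout $\{v\le v_0\}$. Along $\{v=0\}$,
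\[
\Omega=(-u)^\kappa\,\Omega_0(\theta),\qquad \sg=u^2\sg_0(\theta),\qquad b=\Lambda(-u)^{-1}\partial_\varphi,
\]
where $\varphi$ is the azimuthal angle.

\item $(\mathcal M,g)$ is the maximal future development of $\{u=-1\}\cup\{v=0\}$. Every sphere $\mathbb S^2_{u,v}$ has positive outgoing expansion. For each fixed $v>0$, its area stays bounded below as $u\to0$.

\item The cone $\{u=-1\}$ is asymptotically flat: for large $v$ its induced metric is that of a Minkowski light cone. Future null infinity is incomplete.

\item The Hawking mass $m$ and the area radius $R$ of $\mathbb S^2_{u,0}$ have a ratio independent of $u$, and
\[
\frac{2m}{R}=\frac{2\kappa}{1+2\kappa}+\OL .
\]

\item The shear $\hXb$ of $\{v=0\}$ with respect to $\partial_u+b$ satisfies
\[
u^2|\hXb|^2=4\kappa|\nu(\theta)|^2+\OL,
\]
where $|\nu|^2$ is the fixed nonzero analytic function given by \eqref{nu}. Along every generator of $\{v=0\}$, the affine length is finite, $\int|\hXb|\,du=\infty$, and the tidal curvature is unbounded.
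\end{enumerate}
\end{bigtheorem}

\begin{remark}
Our $v$ is the regular coordinate called $\hat v$ in \cite{RSR}. Taking $\kappa=\epsilon^2$ gives $m/R\sim\epsilon^2$, and $|\hXb|\sim\epsilon/|u|$ outside a set of small area. Thus we recover the singular behavior of \cite[Theorem 1]{RSR}, with $C^\infty$ in place of $C^{1,c\epsilon^2}$.
\end{remark}

\begin{remark}
The bound $\kappa<1/2$ is sharp. If item 2 held with $\kappa\ge1/2$, the area of $\mathbb S^2_{u,v}$ would be $u^2$ times that of $\mathbb S^2_{-1,v|u|^{2\kappa-1}}$. It would tend to zero for every $v\le v_0$, contradicting item 3. The excluded values $\kappa=\frac12-\frac1n$, $n\ge3$, come from possible resonances in the Taylor expansion at the cone. We do not know whether they can be included.
\end{remark}

\begin{remark}
Like the main theorem of \cite{RSR}, Theorem \ref{main} concerns only the exterior. The construction of \cite{SR1} does not apply to our cones, and we do not know whether they admit regular interiors. We therefore do not obtain a naked singularity from complete smooth data.
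\end{remark}

\subsection{Comparison with Earlier Work}

The closest smooth examples are those of Cicortas and Kehle \cite{CK}. They construct smooth exteriors for the spherically symmetric Einstein-scalar field system which are discretely self-similar along the cone and have small mass ratio. Their observation that \emph{oscillating} ingoing data keep the transversal derivative small is an important ingredient here. Other exterior constructions with matter appear in \cite{AW,Zhe}. Naked singularities from regular data are known for fluids \cite{GHJ} and, locally, in $2+1$ dimensions \cite{CR}. In vacuum, Shlapentokh-Rothman \cite{SR2} developed formal expansions of twisted self-similar solutions around the cone. To our knowledge, no vacuum exterior with $C^2$ data, or with $\kappa$ not small, was previously known.

In \cite{RSR} the shift $b$ is small and far from Killing relative to its size. The resulting shear forces the outgoing shear to have size $\epsilon^{-1}$ on the cone, and the H\"older singularity is introduced in order to dissipate it. Here $b$ has size $\Lambda$, while $\sg_0$ is within $\OL$ of a round metric. The ingoing shear has size $\sqrt\kappa$, but it oscillates along the generators, and the outgoing shear is only $\OL$.

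\subsection{Connections to Null Dust and to Analytic Methods}

High-frequency vacuum waves are known to behave like null dust \cite{CB,Bur}. Luk and Rodnianski \cite{LR} proved local versions of this principle in double-null gauge. Our limiting dust solution is the time reverse of the linear-mass Vaidya naked singularity \cite{HWE}. We need an approximation at all scales at once, and we prove it directly.

The estimates use norms which are analytic in the angles, with the supremum inside the sum as in \cite{Che}. Near the cone we argue in the manner of Fuchsian theory \cite{KR}. The idea of moving the shift to the outgoing direction near $\{u=0\}$ comes from \cite{RSR}.

\section{Preliminaries}

\subsection{Equations of the Double-Null Foliation}

We allow a second shift $\bb$, replacing $d\theta-b\,du$ in \eqref{form} by $d\theta-b\,du-\bb\,dv$. Put $L=\partial_v+\bb$ and $\Lb=\partial_u+b$, and let $D,\Db$ be the corresponding Lie derivatives of sphere tensors. Define $X,\Xb,W,\eta,\etab$ by
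\begin{equation}\label{defs}
\begin{gathered}
D\sg=2X,\qquad \Db\sg=2\Xb,\qquad D\log\Omega=W,\\
[L,\Lb]=-2\Omega^2(\eta-\etab)^\sharp,\qquad \eta+\etab=2d\log\Omega .
\end{gathered}
\end{equation}
In the notation of \cite{RSR}, $X=\Omega\chi$, $\Xb=\Omega\underline\chi$ and $W=-2\Omega\omega$. The operations $d,\nabla,\dv,\tr,\sharp$ and the Gauss curvature $\slashed K$ refer to $\sg$, and a hat denotes the trace-free part. Set
\begin{align*}
Q(X,\Xb)_{AB}&=X_A{}^C\Xb_{CB}+\Xb_A{}^CX_{CB}-\tfrac12\tr\Xb\,X_{AB}-\tfrac12\tr X\,\Xb_{AB},\\
S(\eta)_{AB}&=\nabla_A\eta_B+\nabla_B\eta_A+2\eta_A\eta_B-\slashed K\sg_{AB}.
\end{align*}
Eliminating curvature from the null structure equations \cite[Chapter 1]{Chr09}, \cite[Section 2.1]{RSR} by means of the Gauss and Codazzi equations gives
\begin{align}
\Db X&=Q(X,\Xb)+\Omega^2S(\eta),\label{eX}\\
D\Xb&=Q(X,\Xb)+\Omega^2S(\etab),\label{eXb}\\
\Db W&=\Omega^2\big(\slashed K+2\eta\cdot\etab-|\etab|^2\big)-\tfrac12X\cdot\Xb+\tfrac12\tr X\tr\Xb,\label{eW}\\
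D\eta&=\dv X-d\tr X+\tr X\,\etab,\label{eeta}\\
\Db\etab&=\dv\Xb-d\tr\Xb+\tr\Xb\,\eta,\label{eetab}\\
D\tr X&=2W\tr X-|X|^2,\label{ray}\\
\Db\tr\Xb&=2(\Db\log\Omega)\tr\Xb-|\Xb|^2.\label{rayb}
\end{align}
For an arbitrary double-null metric, each of \eqref{eX} and \eqref{eXb} is equivalent to $\Ric_{AB}=0$. Given this, \eqref{eW} is equivalent to $\Ric_{L\Lb}=0$. The last four equations are equivalent to the vanishing of $\Ric_{LA}$, $\Ric_{\Lb A}$, $\Ric_{LL}$ and $\Ric_{\Lb\Lb}$, respectively.

The second line of \eqref{defs} alone implies
\begin{equation}\label{comm}
\tfrac12(D\Db-\Db D)\sg=\tfrac12\mathcal L_{[L,\Lb]}\sg=\Omega^2\big(S(\etab)-S(\eta)\big).
\end{equation}

\begin{lemma}\label{bianchi}
Suppose that $\Ric_{AB}=0$, $\Ric_{L\Lb}=0$ and $\Ric_{LA}=0$. Then
\[
(\Db+\tr\Xb)\Ric_{LL}=0,\qquad (D+\tr X)\Ric_{\Lb A}=0 .
\]
The same statement holds with the two null directions interchanged.
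\end{lemma}

\begin{proof}
The scalar curvature vanishes, so the spacetime divergence of $\Ric(T,\cdot)^\sharp$ equals $\frac12\Ric^{\alpha\beta}(\mathcal L_Tg)_{\alpha\beta}$ for every vector field $T$. Take $T=L$, or take $T$ tangent to the spheres with $[L,T]=0$. In both cases $\mathcal L_Tg$ vanishes on $(L,L)$, $(\Lb,\Lb)$ and $(L,\partial_A)$, so this divergence is zero. The vector $\Ric(T,\cdot)^\sharp$ is $-\frac12\Omega^{-2}\Ric_{LL}\Lb$ in the first case and $-\frac12\Omega^{-2}\Ric_{\Lb T}L$ in the second. The spacetime divergences of $\Omega^{-2}\Lb$ and $\Omega^{-2}L$ are $\Omega^{-2}\tr\Xb$ and $\Omega^{-2}\tr X$, which gives both equations.
\end{proof}

\subsection{Analytic Norms}

Let $\gamma$ be the unit round metric and $\nab$ its connection. The group $SU(2)=\{\xi\in\mathbb C^2:|\xi|=1\}$ double covers the oriented orthonormal frame bundle of $\gamma$. We identify a tensor field with its array of components, which is a function on $SU(2)$. There are left-invariant vector fields $E_1,E_2,E_3$, with $[E_i,E_j]=\pm E_k$ for distinct indices, such that $\nab f=(E_1f,E_2f)$ and $E_3$ acts on tensors by a constant matrix.

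For words $E^I=E_{i_1}\cdots E_{i_n}$, set
\[
|f|_n=\max_{|I|=n}\sup_{SU(2)}|E^If|,\qquad \|f\|_{\mathcal A_\sigma}=\sum_{n\ge0}\frac{\sigma^n}{n!}|f|_n .
\]
The spaces $\mathcal A_\sigma$ are Banach algebras, and $\nab$ maps $\mathcal A_\sigma$ boundedly to $\mathcal A_{\sigma'}$ for $\sigma'<\sigma$. Polynomials in $\xi,\bar\xi$ belong to every $\mathcal A_\sigma$, because those of bounded degree form a finite-dimensional space invariant under the $E_i$. The norm of $\gamma$ does not depend on $\sigma$.

If $f$ also depends on a point of a parameter set $\mathcal U$, and $\sigma,\omega$ are positive functions on $\mathcal U$, define
\begin{equation}\label{norms}
\|f\|_{[\omega]}=\sum_{n\ge0}\sup_{\mathcal U}\frac{\sigma^n|f|_n}{\omega\,n!},\qquad
\|f\|'_{[\omega]}=\sum_{n\ge0}\frac1{n+1}\sup_{\mathcal U}\frac{\sigma^n|f|_n}{\omega\,n!}.
\end{equation}
Leibniz's rule and a shift of the index give
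\begin{equation}\label{alg}
\|fg\|_{[\omega_1\omega_2]}\lesssim\|f\|_{[\omega_1]}\|g\|_{[\omega_2]},\qquad
\|fg\|'_{[\omega_1\omega_2]}\lesssim\|f\|_{[\omega_1]}\|g\|'_{[\omega_2]},\qquad
\|\nab f\|'_{[\omega/\sigma]}\lesssim\|f\|_{[\omega]} .
\end{equation}
Here $fg$ is any contraction with $\gamma$, and the constants depend only on the tensor types. If $\sigma\le\sigma_0$, then $\|f\|_{[1]}\le2\sup_{\mathcal U}\|f\|_{\mathcal A_{2\sigma_0}}$.

Let $Z=\partial_\varphi$, let $\mathcal R_t$ be its flow, and put $\Pi f=\frac1{2\pi}\int_0^{2\pi}\mathcal R_t^*f\,dt$. Rotations act by left translations, so they preserve $|f|_n$. If $\Pi f=0$, we put $\LZ^{-1}f=\frac1{2\pi}\int_0^{2\pi}t\,\mathcal R_t^*f\,dt$. For fixed real $c\ne0$,
\begin{equation}\label{res}
(\Lambda\LZ+c)^{-1}=\frac{1}{\Lambda(e^{2\pi c/\Lambda}-1)}\int_0^{2\pi}e^{ct/\Lambda}\mathcal R_t^*\,dt=c^{-1}\Pi+\OL
\end{equation}
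in operator norm on every $\mathcal A_\sigma$.

\section{Self-Similarity with Large Twist and an Outline of the Proof}

\subsection{The Reduced System}

Set
\[
a=1-2\kappa,\qquad \tau=-\log(-u).
\]
Until Section \ref{secII} we take $\bb=0$, and we use angles for which $b=0$ on $\{v=0\}$. These differ from the angles of Theorem \ref{main} by a $u$-dependent rotation.

A sphere tensor $T$ has \emph{degree} $\ell$ if
\[
T(u,v)=(-u)^\ell\,\mathcal R_{\Lambda\tau}^*\,T\big(-1,v(-u)^{-a}\big).
\]
We require $\sg,\Omega,b,\eta,\Xb,X,W$ to have degrees $2,\kappa,-1,0,1,2-a,-a$, respectively. Then $u\partial_u+av\partial_v+\Lambda Z$ is homothetic. All our equations are homogeneous, so it suffices to solve them on $\{u=-1\}$. There
\[
\Db T=(\mathcal T-\ell+\mathcal L_b)T,\qquad \mathcal T=\Lambda\LZ+av\partial_v .
\]

We regard $p=(\sg,\log\Omega,b,\eta,\Xb)$ and $q=(X,W)$ as independent unknowns, with $\etab=2d\log\Omega-\eta$, and write $w=(p,q)$. The \emph{reduced system} is
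\begin{equation}\label{red}
\partial_vp=F_p(w),\qquad \mathcal Tq=F_q(w).
\end{equation}
Its first part consists of
\[
\partial_v\sg=2X,\qquad \partial_v\log\Omega=W,\qquad \partial_vb=-2\Omega^2(\eta-\etab)^\sharp,
\]
together with \eqref{eeta} and \eqref{eXb}. Its second part consists of \eqref{eX} and \eqref{eW}. Note that $F_q$ is affine in $q$.

\subsection{The Vaidya Background and the Wave Profile}

Put $\mu=2\kappa/(1+2\kappa)$ and $\rho_0=1-\mu$, so that $\mu<\rho_0$ and $\mu=2\kappa\rho_0$. Define $\rho(v)\ge\rho_0$ for $v\ge0$ by
\begin{equation}\label{rho}
v=(\rho-\rho_0)(\rho-\mu)^{-2\kappa}.
\end{equation}
Then $\rho$ is analytic near $[0,\infty)$, $\rho'>0$, and $av\rho'=(\rho-\mu)(\rho-\rho_0)/\rho$. Hence $r=(-u)\rho(v(-u)^{-a})$ satisfies
\[
r_u=-1+\frac{2M}r,\qquad 2M=\mu\rho_0(-u).
\]
The metric with $\sg=r^2\gamma$, $\Omega^2=r_v$ and $b=0$ is the outgoing Vaidya metric with mass $M(u)$. Using $r_{uv}=-2Mr_v/r^2$, one checks that it satisfies \eqref{eX}--\eqref{ray}. It fails only \eqref{rayb}.

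The missing energy will be supplied by a gravitational wave.

\begin{lemma}\label{wave}
There is a $\gamma$-trace-free symmetric $2$-tensor $N$, belonging to every $\mathcal A_\sigma$, such that $\Pi N=0$ and $\Pi|N|_\gamma^2=4\kappa\rho_0^2$.
\end{lemma}

\begin{proof}
With a suitable orientation, trace-free symmetric tensors correspond to the functions $f=N_{11}+iN_{12}$ satisfying $f(e^{i\alpha}\xi)=e^{4i\alpha}f(\xi)$, and $|N|^2_\gamma=2|f|^2$. The rotation $\mathcal R_t$ acts by $\xi\mapsto(e^{it/2}\xi_1,e^{-it/2}\xi_2)$. With $x=|\xi_1|^2$ and $y=|\xi_2|^2$, let
\begin{equation}\label{nu}
\nu=\xi_1^4(x+i\sqrt{15}\,y)+\xi_1^3\xi_2(\sqrt6\,x+i\sqrt{10}\,y)+\xi_1\xi_2^3(\sqrt6\,y+i\sqrt{10}\,x)+\xi_2^4(y+i\sqrt{15}\,x).
\end{equation}
The four terms have azimuthal frequencies $2,1,-1,-2$. Therefore $\Pi\nu=0$ and
\[
\Pi|\nu|^2=x^4(x^2+15y^2)+x^3y(6x^2+10y^2)+xy^3(6y^2+10x^2)+y^4(y^2+15x^2)=(x+y)^6=1.
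\]
Take $f=\sqrt{2\kappa}\,\rho_0\,\nu$.
\end{proof}

Let $H=\LZ^{-1}N$. Let $\bar w=(\bar p,\bar q)$ be the Vaidya values on $\{u=-1\}$, except that we add $\rho N$ to $\Xb$. For the Vaidya values of $\sg$ and $X$ we have $Q(X,\rho N)=\rho'N=\partial_v(\rho N)$, and $\rho N$ does not contribute to \eqref{eW}. Consequently
\begin{equation}\label{barw}
\partial_v\bar p-F_p(\bar w)=0,\qquad \mathcal T\bar q-F_q(\bar w)=(-\rho'N,0).
\end{equation}

\subsection{Outline}

In Section \ref{secdata} we solve the constraints on $\{v=0\}$ and correct $\bar w$ so that its error is small and vanishes to high order at $v=0$. In Section \ref{secI} we solve \eqref{red} on an arbitrarily long interval of $v$, with a solution holomorphic in $v$. This gives Region I, where $v(-u)^{-a}$ is bounded. In Section \ref{secII} we attach an asymptotically flat cone and solve up to $\{u=0\}$; this is Region II. Section \ref{secend} verifies the assertions of the theorem.

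\section{Setting up the Characteristic Initial Data}\label{secdata}

Fix $v_*>0$. Choose bounded convex open sets $\mathcal D\Subset\mathcal D'\subset\mathbb C$, invariant under conjugation and containing $[0,v_*]$, such that $\rho$ is holomorphic and $\rho\rho'\neq0$ near $\overline{\mathcal D'}$. For complex $v$, all contractions are extended bilinearly.

In this section and the next, $f=\OL$ means that for each $\sigma$ the quantity $\Lambda\sup_{\mathcal D'}\|f\|_{\mathcal A_\sigma}$ is bounded for all $\Lambda$ above a threshold depending on $\sigma$. This property is preserved by angular differentiation.

\begin{lemma}\label{data}
There is $p_0=(\sg_0,\log\Omega_0,0,\eta_0,\Xb_0)=\bar p(0)+\OL$ whose self-similar extension along $\{v=0\}$ satisfies $\Db\sg=2\Xb$, \eqref{eetab} and \eqref{rayb}. Moreover $\tr\Xb_0=-2$ and $\Pi|\hXb_0|^2=4\kappa$.
\end{lemma}

\begin{proof}
Regard $H$ as an endomorphism. For a $Z$-invariant function $A$, put
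\[
\sg_0=\rho_0^2\,\gamma\exp\Big(\frac{2AH}{\rho_0\Lambda}\Big),\qquad \Xb_0=-\sg_0+\frac\Lambda2\LZ\sg_0 .
\]
The second formula is $\Db\sg=2\Xb$. The area form of $\sg_0$ is that of $\rho_0^2\gamma$, so $\tr\Xb_0=-2$ and $\hXb_0=\frac\Lambda2\LZ\sg_0$. Expanding the exponential and using $ZA=0$, we find
\[
\Pi|\hXb_0|^2=4\kappa A^2+\Lambda^{-1}\mathcal E(A,\Lambda^{-1}),
\]
where $\mathcal E$ is a power series which converges on bounded subsets of $\mathcal A_\sigma\times\mathbb R$ and contains no derivatives of $A$. The contraction principle, in the $Z$-invariant part of $\mathcal A_\sigma$, gives $A=1+\OL$ with $\Pi|\hXb_0|^2=4\kappa$. By local uniqueness, $A$ does not depend on $\sigma$. In particular $\hXb_0=\rho_0N+\OL$.

Equations \eqref{rayb} and \eqref{eetab} now read
\[
4\Lambda Z\log\Omega_0=4\kappa-|\hXb_0|^2,\qquad (\Lambda\LZ-2)\etab_0=\dv\hXb_0-4d\log\Omega_0 .
\]
We solve the first by
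\[
\log\Omega_0=\tfrac12\log\rho'(0)+(4\Lambda)^{-1}\LZ^{-1}\big(4\kappa-|\hXb_0|^2\big).
\]
The right side of the second is then $\rho_0^{-1}\dv_\gamma N+\OL$. Since $\Pi N=0$, \eqref{res} gives $\etab_0=\OL$. Finally, put $\eta_0=2d\log\Omega_0-\etab_0$.
\end{proof}

\begin{lemma}\label{approx}
For every integer $J\ge0$ there is $w^{(J)}=\bar w+\OL$, holomorphic in $v$, such that $p^{(J)}(0)=p_0$ and
\begin{equation}\label{errors}
\partial_vp^{(J)}-F_p(w^{(J)})=v^J\OL,\qquad \mathcal Tq^{(J)}-F_q(w^{(J)})=v^J\OL .
\end{equation}
\end{lemma}

\begin{proof}
Take $p^{(0)}=\bar p+p_0-\bar p(0)$ and $q^{(0)}=\bar q+(\Lambda^{-1}\rho'H,0)$. Then \eqref{errors} holds by \eqref{barw}.

Suppose that \eqref{errors} holds with $J=j$. Since $b$ vanishes at $v=0$, adding $v^j(X_j,W_j)$ to $q$ changes the $v^j$ coefficient of the second error by
\[
\mathcal M_j(X_j,W_j)=\Big(\big(\Lambda\LZ+a(j+1)-2\big)X_j-Q(X_j,\Xb_0),\ \ \big(\Lambda Z+a(j+1)\big)W_j+\mathcal B_0X_j\Big).
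\]
Here $\mathcal B_0$ is a multiplication operator, bounded uniformly in $\Lambda$. We claim that $\mathcal M_j^{-1}$ is bounded on each $\mathcal A_\sigma$, uniformly for large $\Lambda$. By \eqref{res}, it suffices to treat the first component.

We have $Q(X,-\sg_0)=-\hat X$. The first component is therefore $\Lambda\LZ+c-\mathcal B$, where:
\begin{itemize}
\item $c$ acts as $a(j+1)-2$ on multiples of $\gamma$, and as $a(j+1)-1$ on $\gamma$-trace-free tensors;
\item $\mathcal B=\mathcal B_N+\OL$, and $\mathcal B_NX$ is a $\gamma$-contraction, bilinear in $N$ and $X$.
\end{itemize}
The hypothesis $2/a\notin\mathbb Z$ makes $c$ invertible. Also $\Pi\mathcal B_N\Pi=0$, because $\Pi N=0$. Put $\mathcal S=(\Lambda\LZ+c)^{-1}$. By \eqref{res}, $(\mathcal S\mathcal B)^2=\OL$. Thus
\[
(1+\mathcal S\mathcal B)\big(1-(\mathcal S\mathcal B)^2\big)^{-1}\mathcal S
\]
is the required bounded inverse.

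We may now choose $q_j=(X_j,W_j)=\OL$ to cancel the $v^j$ coefficient of the second error. The equation for $q_j$ also gives $\Lambda\LZ q_j=\OL$, so both errors remain $v^j\OL$. Next add $v^{j+1}p_{j+1}$ to $p$, with $p_{j+1}=\OL$ chosen to cancel the $v^j$ coefficient of the first error. This changes the second error only by $v^{j+1}\OL$. Both errors now vanish to order $j+1$. Dividing by $v$ and using the maximum principle completes the induction.
\end{proof}

\section{The Fixed Point Argument for Region I}\label{secI}

\begin{proposition}\label{regI}
For large $\Lambda$, the system \eqref{red} has a solution $w$ which is holomorphic on $\mathcal D$, real for real $v$, and satisfies
\[
p(0)=p_0,\qquad \sup_{\mathcal D}\|w-\bar w\|_{\mathcal A_8}\le C(\kappa,v_*)\Lambda^{-1}.
\]
It defines a real analytic vacuum metric $g^I$ on $\{u<0,\ v(-u)^{-a}\in\mathcal D\cap\mathbb R\}$.
\end{proposition}

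\subsection{Norms}

Append $\nab\sg$, $\nab\log\Omega$ and $\nab b$ to $p$, and append the differentiated equations to \eqref{red}. Inspection of the equations gives
\begin{equation}\label{struct}
F_p=A_1\cdot\nab w+F_p^0,\qquad F_q=A_2\cdot\nab p-b\cdot\nab q+F_q^0 .
\end{equation}
Here $F_p^0,F_q^0$ are polynomials in $w$, $\sg^{-1}$ and $\Omega^2$, while $A_1,A_2$ are polynomials in $\sg$, $\sg^{-1}$ and $\Omega^2$ alone. In particular, the large nonspherical quantity $\Xb$ never multiplies a derivative of $w$.

On $\mathcal U=\mathcal D\setminus\{0\}$ put
\[
t=\big(|v|/\sup\nolimits_{\mathcal D}|v|\big)^{1/2},\qquad \sigma=\sigma_0e^{-t},\qquad \sigma_0\ge24 .
\]
In this section $\|\cdot\|_\beta$ and $\|\cdot\|'_\beta$ denote the norms \eqref{norms} with weight $t^\beta$. For real $k$ define
\[
I_kf(v)=\int_0^1\mathcal R^*_{k\log\lambda}f(\lambda v)\,\frac{d\lambda}\lambda .
\]
If $f$ is holomorphic and $f(0)=0$, then $(v\partial_v+k\LZ)I_kf=f$. For $\beta>0$ we have, uniformly in $k$,
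\begin{equation}\label{gain}
\|I_kf\|_\beta\le\frac2\beta\|f\|_\beta,\qquad \|I_kf\|_\beta\le4\|f\|'_{\beta+1}.
\end{equation}
Indeed, $d\lambda/\lambda=2dt'/t'$. The first bound follows from the monotonicity of $\sigma$. The second follows from
\[
2\int_0^t(t'/t)^\beta e^{-n(t-t')}dt'\le\frac4{n+1}.
\]

\subsection{The Estimates}

\begin{proof}[Proof of Proposition \ref{regI}]
We seek $w=w^{(J)}+\tilde w$, where $\tilde w$ is a holomorphic fixed point of
\[
\tilde p\mapsto I_0\Big(v\big[F_p(w^{(J)}+\tilde w)-\partial_vp^{(J)}\big]\Big),\qquad
\tilde q\mapsto a^{-1}I_{\Lambda/a}\Big(F_q(w^{(J)}+\tilde w)-\mathcal Tq^{(J)}\Big).
\]
We work in the ball
\[
\|\tilde w\|_*:=\|\tilde p\|_{2J+1}+\|\tilde q\|_{2J}\le\Lambda^{-1/2}.
\]
The map preserves reality and the relation between the appended variables and the original ones. By \eqref{errors} and \eqref{gain}, the image of $0$ has norm $\OL$.

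Let $\tilde w_1,\tilde w_2$ lie in the ball, and write $\delta$ for differences. By \eqref{struct}, $\delta F_p$ and $\delta F_q$ consist of three kinds of terms.

\emph{(i) The terms $A_1\cdot\nab\delta w$ and $A_2\cdot\nab\delta p$.} The background values $\rho^2\gamma$ and $\rho'$ of $\sg$ and $\Omega^2$ are constant on $SU(2)$. Hence, once $\Lambda$ is large depending on $\sigma_0$ and $J$, the norms $\|A_i\|_0$ are bounded independently of $\sigma_0$ and $J$. The inverse metric is controlled by a Neumann series. Since $|v|$ is a constant multiple of $t^2$, \eqref{alg} gives
\[
\|vA_1\cdot\nab\delta w\|'_{2J+2}+\|A_2\cdot\nab\delta p\|'_{2J+1}\le C_1\sigma_0^{-1}\|\delta w\|_*,
\]
with $C_1$ independent of $\sigma_0$ and $J$. We apply the second bound in \eqref{gain}.

\emph{(ii) The terms $\delta A_1\cdot\nab\tilde w_2$, $\delta A_2\cdot\nab\tilde p_2$, $\delta b\cdot\nab\tilde q_2$ and $b_1\cdot\nab\delta q$.} We have $\|b_1\|_1=O(\Lambda^{-1/2})$, because $b^{(J)}=\OL$ vanishes at $v=0$. Each of these terms is therefore $O(\Lambda^{-1/2})\|\delta w\|_*$ in the norm $\|\cdot\|'_{2J+1}$. We again apply the second bound in \eqref{gain}, using the factor $v$ in the $p$-equation.

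\emph{(iii) The terms $\delta F_p^0$, $\delta F_q^0$, and those in which $\nab$ falls on $w^{(J)}$.} For large $\Lambda$, the norms $\|w^{(J)}\|_0$ and $\|\nab w^{(J)}\|_0$ exceed those of $\bar w$ by at most $1$. These terms are thus bounded in $\|\cdot\|_{2J}$ by $C_2(\sigma_0)\|\delta w\|_*$, with $C_2$ independent of $J$. We apply the first bound in \eqref{gain}.

The Lipschitz constant of the map is consequently at most
\[
C\big(C_1\sigma_0^{-1}+C_2(\sigma_0)J^{-1}\big)+C(\sigma_0,J)\Lambda^{-1/2}.
\]
Choose first $\sigma_0$, then $J$, and then $\Lambda$ so that this is at most $1/2$. We obtain a fixed point with $\|\tilde w\|_*=\OL$. Since $\sigma\ge8$, the stated estimate follows.

Extend the solution self-similarly. The extension is real analytic, and it remains to show that it is vacuum. By \eqref{eX}, \eqref{eXb} and \eqref{comm},
\[
D\big(\Xb-\tfrac12\Db\sg\big)=0 .
\]
The quantity in parentheses vanishes at $v=0$ by Lemma \ref{data}. Thus all of \eqref{defs} holds, and $\Ric_{AB}=\Ric_{L\Lb}=\Ric_{LA}=0$.

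The function $f=\Ric_{LL}$ has degree $-2a$. By Lemma \ref{bianchi}, on $\{u=-1\}$ it satisfies $(\mathcal T+2a+\mathcal L_b+\tr\Xb)f=0$. If $f_jv^j$ were its first nonzero Taylor term, we would have
\[
\big(\Lambda Z+a(j+2)-2\big)f_j=0 .
\]
This contradicts \eqref{res} and $2/a\notin\mathbb Z$. Hence $\Ric_{LL}=0$ by analyticity.

Finally, $\Ric_{\Lb A}$ and $\Ric_{\Lb\Lb}$ vanish at $v=0$ by Lemma \ref{data}. Lemma \ref{bianchi} propagates the vanishing of the first, and its mirror version then propagates the vanishing of the second.
\end{proof}

\section{The Fixed Point Argument for Region II}\label{secII}

Replace $v$ by $z=v^{1/a}$. In this section $L,X,W,\Omega$ refer to the coordinates $(u,z)$, in which \eqref{defs}--\eqref{rayb} keep their form. For a large constant $Y$, put
\[
s=\log\frac{z}{Y|u|},\qquad \mathcal U=\{-1\le u<0,\ s\ge0\}.
\]
Apply Proposition \ref{regI} with $v_*=(e^3Y)^a$, so that $g^I$ is defined for $s\le3$. We write $o(1)$ for quantities which become arbitrarily small when first $Y$, and then $\Lambda$, is taken large. With this order of choices, the constants $C$ are independent of $Y$ and $\Lambda$.

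Fix a smooth function $\vartheta(s)$ equal to $1$ for $s\le1$ and to $0$ for $s\ge2$. We \emph{prescribe} the shift $b=\vartheta b^I$, and we treat the second shift $\bb$ as an unknown. Introduce
\[
h=z^{-2}\sg,\quad B=z\bb,\quad \mathsf X=z^{-1}X,\quad \mathsf W=zW,\quad \underline{\mathsf X}=z^{-1}\Xb,\quad \psi=d\log\Omega,
\]
and group the unknowns as
\[
U=(h,\nab h,B,\nab B,\mathsf X,\mathsf W,\etab),\qquad V=(\Omega^2,\psi,\underline{\mathsf X}),\qquad \eta=2\psi-\etab .
\]
Let $U_*$ be the value with $h=\mathsf X=\gamma$ and all other entries zero.

\subsection{Attaching an Asymptotically Flat Cone}

By \eqref{rho},
\[
z=(r-\rho_0|u|)^{1/a}(r-\mu|u|)^{-2\kappa/a}.
\]
Hence $r/z$ is an analytic function of $|u|/z$ near $0$, with value $1$ at $0$. The Vaidya metric therefore has $U-U_*=O(|u|/z)$ and $r_z=1+O(|u|/z)$. Proposition \ref{regI} and the rotation invariance of the norms now give, uniformly on $\{0\le s\le2\}$,
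\begin{equation}\label{Ibounds}
\|U^I-U_*\|_{\mathcal A_4}+\big\||u|b\big\|_{\mathcal A_4}+\big\||u|z\partial_zb\big\|_{\mathcal A_4}=o(1),\qquad \|V^I\|_{\mathcal A_4}\le C .
\end{equation}
Derivatives in $z$ are controlled here by Cauchy's estimate in $v$.

On $\{s=0\}$ we take the data $U^I,V^I$. On $\{u=-1\}$ we set
\[
B=0,\qquad \sg=r^2\gamma+\vartheta\,(\sg^I-r^2\gamma),\qquad X=\tfrac12\partial_z\sg .
\]
Since $\tr X>0$, equation \eqref{ray} determines $W$ algebraically. We then obtain $\Omega$ and $\eta$ by integrating $\partial_z\log\Omega=W$ and the linear equation \eqref{eeta} from $s=0$.

These data are smooth and agree with $g^I$ for $s\le1$. For $s\le2$, Cauchy's estimate and Gr\"onwall's inequality show that $U$ and $\log\Omega$ differ from the Vaidya values by $\OL$ in $\mathcal A_2$. For $s\ge2$ the equations integrate to
\begin{equation}\label{far}
\sg=r^2\gamma,\qquad \Omega^2=e^{2f(\theta)}r_z,\qquad \etab=r^{-2}\etab_\infty(\theta).
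\end{equation}
Consequently
\begin{equation}\label{bdry}
\sup_{\partial\mathcal U}\|U-U_*\|_{\mathcal A_2}=o(1),\qquad |\mathsf W|\le C/z\ \text{ on }\{u=-1,\ s\ge2\},
\end{equation}
where $\partial\mathcal U=\mathcal U\cap(\{s=0\}\cup\{u=-1\})$.

\subsection{Equations and Norms}

For $U$ we impose \eqref{eX}, \eqref{eW}, \eqref{eetab} and
\[
\Db\sg=2\Xb,\qquad \Db\,\bb=\partial_zb+2\Omega^2(\eta-\etab)^\sharp .
\]
The last equation is the commutator relation in \eqref{defs}. Since $|u|/z=Y^{-1}e^{-s}$, these equations take the form
\begin{equation}\label{Ueq}
|u|\partial_uU=e^{-s}\mathcal F,\qquad \mathcal F=Y^{-1}\mathcal F_1(U,V)+\mathcal F_2(U).
\end{equation}
The term $\mathcal F_1$ is a fixed polynomial in $U,h^{-1},V,\nab U,\nab V$. It is affine in $(\nab U,\nab V)$ and has degree at most three in $(V,\nab V)$. The term $\mathcal F_2$ collects the contributions of $b$. It is affine in $(U,\nab U)$, and by \eqref{Ibounds} its coefficients are $o(1)$ in $\mathcal A_2$ and supported in $\{s\le2\}$.

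For $V$ we impose $D\log\Omega=W$ and \eqref{eXb}. These give the linear equations
\begin{equation}\label{Veq}
\begin{gathered}
(z\partial_z+\mathcal L_B)\Omega^2=2\mathsf W\Omega^2,\qquad (z\partial_z+\mathcal L_B)\psi=d\mathsf W,\\
(z\partial_z+\mathcal L_B)\underline{\mathsf X}=Q_h(\mathsf X,\underline{\mathsf X})-\underline{\mathsf X}+\Omega^2S_h(\etab),
\end{gathered}
\end{equation}
where $Q_h,S_h$ are formed with $h$. They propagate $\Omega^2>0$ and $\psi=d\log\Omega$. At $U=U_*$,
\begin{equation}\label{damp}
Q_h(\mathsf X,\underline{\mathsf X})-\underline{\mathsf X}=-\tfrac12(\tr_\gamma\underline{\mathsf X})\gamma,
\end{equation}
which is minus an orthogonal projection of $\underline{\mathsf X}$.

Fix $\varepsilon=1/20$ and $\sigma=e^{-\varepsilon s}$. From now on $\|\cdot\|_\beta$ and $\|\cdot\|'_\beta$ denote the norms \eqref{norms} on $\mathcal U$ with weight $e^{\beta s}$. We apply them to continuous maps from $\mathcal U$ to smooth tensors. By \eqref{alg}, $\|\nab f\|'_{\beta+\varepsilon}\lesssim\|f\|_\beta$.

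The shift $B$ need not decay as $s\to\infty$, so it must be kept in the transport operator.

\begin{lemma}\label{transport}
There is $\delta_0>0$ with the following property. Let $\mathcal P$ be a constant orthogonal projection, possibly zero, and suppose that $\|B\|_0+\|\nab B\|_0+\|\mathcal G\|_0\le\delta_0$. For $\beta\ge\varepsilon$, the solution of
\[
(z\partial_z+B\cdot\nab+\mathcal P)f=\mathcal Gf+F
\]
satisfies $\|f\|_\beta\le C\big(\sup_{s=0}\|f\|_{\mathcal A_2}+\|F\|'_\beta\big)$.
\end{lemma}

\begin{proof}
The method of characteristics gives a solution which is smooth in the angles. Restrict to a compact set $\mathcal U\cap\{u\le u_1,\ z\le z_1\}$. On it, let $f_n,F_n,\mathcal G_n$ be the suprema occurring in \eqref{norms}, with weights $e^{\beta s},e^{\beta s},1$, respectively. Put $B_0=\sup|B|_0$ and $B_k=\sup\sigma^{k-1}|B|_k/k!$ for $k\ge1$. Since $E_3$ acts algebraically, $\sum_kB_k\le C\delta_0$.

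For $|I|=n$, the commutator $[E^I,E_j]$ is a signed sum of at most $n$ words of length $n$. Hence
\[
\big|[E^I,B\cdot\nab]f\big|\le Cn|B|_0|f|_n+C\sum_{k=1}^n\binom nk|B|_k|f|_{n-k+1}.
\]
Apply $E^I$ to the equation and integrate along the real vector field $z\partial_z+B^AE_A$. The term $\mathcal P$ has a favorable sign, and we obtain
\[
f_n\le\sup_{s=0}\frac{|f|_n}{n!}+\frac{C}{\beta+n\varepsilon}\Big(F_n+\sum_{k=0}^n\mathcal G_kf_{n-k}+nB_0f_n+n\sum_{k=1}^nB_kf_{n-k+1}\Big).
\]
No $f_k$ with $k>n$ appears, and $\beta+n\varepsilon\ge\varepsilon(n+1)$. Sum over $n\le n_1$ and, for small $\delta_0$, absorb the last three terms. Then let $n_1\to\infty$ and exhaust $\mathcal U$.
\end{proof}

\subsection{The Estimates}

\begin{proposition}\label{regII}
For $Y$ and then $\Lambda$ sufficiently large, \eqref{Ueq} and \eqref{Veq} have a smooth solution on $\mathcal U$ with the above data, and
\begin{equation}\label{IIbounds}
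\|U-U_*\|_0=o(1),\qquad \|\Omega^2\|_\varepsilon+\|\mathcal F\|'_{1/2}\le C .
\end{equation}
It defines a vacuum metric which equals $g^I$ on $\{s\le1\}$. On $\{z\le eY\}$, the vector field $u\partial_u+z\partial_z+\Lambda Z$ is homothetic.
\end{proposition}

\begin{proof}
\emph{Existence.} Consider the ball $\|U-U_*\|_0\le\delta_1$, where $\delta_1$ is a small absolute constant. Given $U$ in this ball, solve \eqref{Veq} for $V$. By \eqref{damp}, each of the three equations has the form in Lemma \ref{transport}, with $\|\mathcal G\|_0\le C\delta_1$ and $\mathcal G$ Lipschitz in $U$. Also
\[
\|d\mathsf W\|'_\varepsilon+\|S_h(\etab)\|'_\varepsilon\le C .
\]
Applying the lemma to the equations in order gives
\[
\|\Omega^2\|_\varepsilon+\|\psi\|_\varepsilon+\|\underline{\mathsf X}\|_{2\varepsilon}\le C .
\]

For two elements of the ball, the differences solve equations of the same type with zero data. The sources $\delta B\cdot\nab V$ cost one further factor $e^{\varepsilon s}$. The remaining sources are bounded in the same way, and we obtain
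\[
\|\delta\Omega^2\|_{2\varepsilon}+\|\delta\psi\|_{2\varepsilon}+\|\delta\underline{\mathsf X}\|_{3\varepsilon}\le C\|\delta U\|_0 .
\]
Each monomial of $\mathcal F_1$ has at most three factors involving $V$ and at most one derivative. Since $3\cdot3\varepsilon+\varepsilon=1/2$, it follows from \eqref{alg} that
\begin{equation}\label{Fbounds}
\|\mathcal F\|'_{1/2}=o(1),\qquad \|\delta\mathcal F\|'_{1/2}\le o(1)\|\delta U\|_0 .
\end{equation}

Define a new $U$ by integrating \eqref{Ueq} at fixed $z$, starting from $\partial\mathcal U$. Along such a line $du/|u|=ds$, and
\[
\int_0^se^{-s'/2}e^{-n\varepsilon(s-s')}\,ds'\le\frac C{n+1}.
\]
Thus the integral of $e^{-s}\mathcal F$ is bounded in $\|\cdot\|_0$ by $C\|\mathcal F\|'_{1/2}$. By \eqref{bdry} and \eqref{Fbounds}, the map is a contraction of the ball. Its fixed point satisfies \eqref{IIbounds}.

\emph{Agreement with $g^I$ and self-similarity.} The same argument gives uniqueness in the ball on any subset of $\mathcal U$ which is stable under decreasing $u$ or $z$. On $\{s\le1\}$, the metric $g^I$ with $B=0$ solves the same problem and lies in the ball by \eqref{Ibounds}. It therefore coincides with our solution there.

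For $0<\lambda<1$, consider the pair $\mathcal R^*_{\Lambda\log\lambda}(U,V)(\lambda u,\lambda z)$. It solves the same equations, its $U$ lies in the ball, and it equals $(U^I,V^I)$ on $\{s\le1\}$. This set contains $\partial\mathcal U\cap\{z\le eY\}$. Uniqueness on $\{z\le eY\}$ proves the self-similarity.

\emph{Smoothness.} Let $\mathscr C^k$ be the class of $C^k$ functions of $(u,z)$ with values in smooth tensors. The solution lies in $\mathscr C^0$. If it lies in $\mathscr C^k$, the equations give $\partial_uU,\partial_zV\in\mathscr C^k$.

Given $V$, the equations for $\sg,\etab,\bb,X,W$, in this order, are \emph{linear} transport equations along the smooth field $\partial_u+b$. Their coefficients and sources involve only $b$, $V$, the earlier unknowns in the list, and angular derivatives of these. Differentiating with respect to the parameter $z$ gives successively $\partial_zU\in\mathscr C^k$. In the same way, differentiating the linear equations \eqref{Veq} with respect to the parameter $u$ gives $\partial_uV\in\mathscr C^k$.

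The corner of $\partial\mathcal U$ causes no difficulty. The solution is smooth on $\{s\le1\}$, and the data on $\{u=-1\}$ are smooth. Locally in the parameter, each transport equation can therefore be started from smooth data on a line of constant $u$ or constant $z$. By induction, the solution is $C^\infty$.

\emph{The remaining Einstein equations.} By \eqref{eX}, \eqref{eXb} and \eqref{comm}, $\Db(X-\frac12D\sg)=0$. The quantity in parentheses vanishes on $\partial\mathcal U$. Thus \eqref{defs} holds, and $\Ric_{AB}=\Ric_{L\Lb}=\Ric_{\Lb A}=0$.

The components $\Ric_{\Lb\Lb}$, $\Ric_{LA}$ and $\Ric_{LL}$ vanish on $\{s\le1\}$. The last two also vanish on $\{u=-1\}$, where we imposed \eqref{eeta} and \eqref{ray}. The mirror version of Lemma \ref{bianchi} gives $\Ric_{\Lb\Lb}=\Ric_{LA}=0$. Lemma \ref{bianchi} itself then gives $\Ric_{LL}=0$.
\end{proof}

\section{Incompleteness of Future Null Infinity, the Hawking Mass, and the Shear}\label{secend}

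We now prove Theorem \ref{main}. Propositions \ref{regI} and \ref{regII} define a smooth vacuum metric on $\mathcal M$.

\medskip\noindent\emph{Coordinates and items 1 and 2.} Transport the angles along $L$ from $\{v=0\}$. This removes $\bb$ and changes nothing for $s\le1$. Then replace $\theta$ by $\mathcal R_{\Lambda\tau}\theta$. The metric takes the form \eqref{form}, with $b=\Lambda(-u)^{-1}Z$ on $\{v=0\}$. The homothety permutes the integral curves of $L$ and preserves the new angles on $\{v=0\}$. It therefore equals $u\partial_u+av\partial_v$ on $\{v\le v_0\}$, where $v_0=(eY)^a$. Analyticity near $\{v=0\}$ and the continuation across it are contained in Proposition \ref{regI}.

\medskip\noindent\emph{Item 3.} The positivity of $\tr X$ follows from Proposition \ref{regI} and \eqref{IIbounds}. In Region II, the area of a sphere is comparable to $z^2$.

The function $u+v$ is a time function, and the sets $\{u\le u_1,\ v\le v_1\}$ are compact. Hence $\mathcal M$ is a development of $\Sigma=\{u=-1\}\cup\{v=0\}$. Suppose that a larger globally hyperbolic development contained a point $P\notin\mathcal M$ in the closure of $\mathcal M$. Choose $P'$ in the timelike future of $P$, and points $P_n\in\mathcal M\cap I^-(P')$ converging to $P$. Along a subsequence, $u(P_n)\to0$ or $v(P_n)\to\infty$. Following $-L$ or $-\Lb$, respectively, from $P_n$ gives a sequence in $J^-(P')\cap\Sigma$ which leaves every compact subset of $\Sigma$. This contradicts the compactness of $J^-(P')\cap\Sigma$.

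\medskip\noindent\emph{Item 4.} We use the coordinates of Section \ref{secII}. By \eqref{far}, the far part of $\{u=-1\}$ has metric $r^2\gamma$, geodesic generator $L'=\partial_r$, and conjugate normal $\Lb'=r_z\Omega^{-2}\Lb$. There \eqref{eXb} becomes
\[
\partial_r\Xb=r^{-1}\hXb+e^{2f}S(\etab),\qquad S(\etab)=-\gamma+O(r^{-2}).
\]
So $\Lb'$ has expansion $-2/r+O(r^{-2})$ and shear $O(r^{-1})$, and $|\etab|=O(r^{-3})$. These are the usual asymptotically flat rates.

The field $\Omega^{-2}\Lb$ is geodesic. Thus the geodesic with initial velocity $\Lb'$ at $(-1,z,\theta)$ has affine length
\[
r_z(-1,z)^{-1}\int_{-1}^0\Omega^2\,du,
\]
where the integral is taken along the geodesic. Let $z_2=e^2Y$, and allow constants to depend on $Y$. For $z\ge z_2$, \eqref{Ueq}, \eqref{bdry} and \eqref{IIbounds} give
\[
|\mathsf W(u,z)|\lesssim z^{-1}+\int_{\log(z/Y)}^\infty e^{-s/2}\,ds\lesssim z^{-1/2}.
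\]
Hence $|L\log\Omega|\lesssim z^{-3/2}$, which is integrable in $z$. It follows that
\[
\Omega^2(u,z,\theta)\lesssim\sup_{\mathbb S^2}\Omega^2(u,z_2,\cdot)\lesssim|u|^{-\varepsilon},
\]
uniformly in $z\ge z_2$. Since $\varepsilon<1$ and $r_z(-1,z)\to1$, the affine lengths are uniformly bounded. Future null infinity is incomplete in the sense of Definition \ref{def}.

\medskip\noindent\emph{Item 5.} We have
\[
\frac{2m}R=1+\frac1{16\pi}\int_{\mathbb S^2_{u,0}}\Omega^{-2}\tr X\tr\Xb\,dA .
\]
This is independent of $u$ by self-similarity. By Proposition \ref{regI}, it differs by $\OL$ from the Vaidya value $1+r_u=\mu$.

\medskip\noindent\emph{Item 6.} By Lemmas \ref{wave} and \ref{data},
\[
u^2|\hXb|^2=|\hXb_0|^2=4\kappa|\nu|^2+\OL .
\]
Along a generator $c$ of $\{v=0\}$, the function $u^2|\hXb|^2$ is periodic in $\tau$, with mean $\Pi|\hXb_0|^2=4\kappa>0$. Therefore $\int|\hXb|\,du=\infty$. The affine length $\int\Omega^2du$ is finite, because $\Omega^2\sim|u|^{2\kappa}$.

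Let $\dot c=\Omega^{-2}\Lb$, and let $\underline\alpha=\mathrm{Riem}(\cdot,\dot c,\cdot,\dot c)$ be the tidal curvature. By self-similarity, $|\underline\alpha|$ equals $|u|^{-2-4\kappa}$ times a periodic function of $\tau$. Suppose that this function vanished identically. Since $\tr\Xb=2/u$, the propagation equation for the shear would make $u^2\Omega^{-2}|\hXb|$ constant along $c$. But this quantity is $|u|^{1-2\kappa}$ times a nonzero periodic function, a contradiction. Hence $|\underline\alpha|$ is unbounded along $c$. In particular, no generator of the cone can be continued in a $C^2$ extension. This completes the proof of Theorem \ref{main}. \qed

\end{document}
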